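\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\X{\mathcal{X}}
\def\St{\mathcal{S}}

\begin{document}

\begin{center}
{\Large\bf Conservative multiplicative noise prevents blow-up in nonlinear Schr\"odinger equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small{\bf Abstract.} We study the nonlinear Schr\"odinger equation on $\R^d$ with a real random potential that is white in time and smooth and homogeneous in space. This noise conserves the mass along every path. We prove that it nevertheless prevents blow-up. If its intensity is large and its correlation length is small, then the solution issued from an arbitrary $H^1$ datum is global and scatters with probability close to one. The result holds in every dimension, for all focusing powers from the mass-critical exponent up to, but excluding, the energy-critical one. On bounded time intervals the absence of blow-up is uniform over bounded adapted bilinear controls. The main step is a dispersive estimate for the linear stochastic equation, valid for all times and for moments of any prescribed order.}
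\end{quote}

\section{Introduction}

This paper concerns the stochastic Schr\"odinger system with bilinear control
\begin{equation}\label{eq}
\begin{aligned}
i\,dX&=\Delta X\,dt+\lambda|X|^{\alpha-1}X\,dt-i\mu X\,dt\\
&\quad+\Big(V_0+\sum_{k=1}^nu_k(t)V_k\Big)X\,dt+iX\,dW,\qquad t>0,\ \xi\in\R^d,\\
X(0)&=x.
\end{aligned}
\end{equation}
Here $\lambda=\pm1$, $\alpha>1$, the potentials $V_k$ and the controls $u_k$ are real, and
\begin{equation}\label{W}
W(t,\xi)=i\sum_{j\ge1}e_j(\xi)\beta_j(t),\qquad \mu=\frac12\sum_{j\ge1}e_j^2 .
\end{equation}
The $e_j$ are real functions and the $\beta_j$ are independent Brownian motions on a filtered probability space $(\Omega,\F,(\F_t),\P)$ satisfying the usual conditions.

Since $W$ is purely imaginary, the noise is a real potential acting in the Stratonovich sense, and $|X(t)|_{L^2}=|x|_{L^2}$ almost surely. This is the conservative case. It describes a laser beam in a randomly fluctuating medium, and excitations in molecular aggregates subject to thermal fluctuations \cite{Bang,RGBC}.

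Barbu, R\"ockner and Zhang \cite{BRZ18} developed the optimal control theory of \eqref{eq}, and Zhang \cite{Z20} extended it to the defocusing mass-critical equation. In the focusing case $\lambda=1$, both works stop below $\alpha=1+4/d$. From that exponent on, the state itself may cease to exist: without noise and potentials, every datum with finite variance and negative energy blows up \cite{Gl}. The cubic equations in dimensions two and three lie in this range. One is thus led to a question that precedes any optimization, and that goes back at least to \cite{Bang,RGBC}: can the noise prevent the collapse?

For non-conservative noise the answer is known to be positive with high probability; see \cite{BRZ17}, and also \cite{HRZ,SZZ}. There the solution is multiplied by a geometric Brownian motion, which drives the mass to zero. No such mechanism exists in the conservative case, and the rigorous results on collapse point the other way: de Bouard and Debussche \cite{dBD05} showed that spatially smooth conservative noise can produce blow-up with positive probability. On the other hand, the simulations in \cite{DDM,BDD} indicate that noise with short spatial correlations arrests the collapse. Global existence was proved in \cite{DT} for the one-dimensional quintic equation with the noise placed in the dispersion, which is a different model. For conservative potential noise, scattering has been obtained when the noise decays in time \cite{HRZ}, or is small and localized in space \cite{FX,FXZ}. We know of no theorem showing that such a noise prevents the blow-up of large solutions on $\R^d$ with high probability.

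We prove such a theorem for spatially homogeneous noise of intensity $\mu$ and correlation length $\ell$. If $\mu\ell^2$ is below a constant that does not depend on the datum, then the probability of blow-up, over the whole half-line $t\ge0$, is $O(\mu^{-2/3})$ as $\mu\to\infty$.

The mechanism is as follows. The It\^o correction $-\mu X$ damps the coherent part of the wave, and strong damping is known to give global solutions \cite{OT}. The idea of extracting dissipation from a conservative noise of high frequency comes from work on transport noise \cite{FL,FGL}. In our equation, however, the damped mass is not dissipated. It reappears in random waves that are scattered again and again, and one must show that they are unlikely ever to refocus.

We do this through a dispersive estimate for the linear equation. Its second moments satisfy a closed equation \cite{DP} and spread at the rate $t^{3/2}$ \cite{JK}. Higher moments have been analysed in scaling limits \cite{GS,BN}, but we need bounds for a fixed noise and all times. Iterating the Burkholder inequality only gives exponential growth. Instead we apply it once, and then decompose the resulting quadratic variation into its mean and a second martingale. This martingale is small because many independent waves contribute to it. The outcome is a linear renewal inequality with a small integrable kernel.

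\section{Formulation of the problem and the main results}

We first fix the notion of solution.

\begin{definition}
Let $x\in H^1$ and $1<\alpha<1+\frac4{(d-2)_+}$. A \emph{local strong $H^1$-solution} of \eqref{eq} is a pair $(X,\tau)$, where $\tau$ is a stopping time with values in $[0,\infty]$ and $X$ is a continuous adapted $H^1$-valued process satisfying \eqref{eq} for $t\le\tau$ as an It\^o equation in $H^{-1}$. It is \emph{unique} if every other such pair $(X',\tau')$ satisfies $X=X'$ on $[0,\tau\wedge\tau']$ almost surely.
\end{definition}

For $2\le r<\infty$ put $\gamma_r=d(\frac12-\frac1r)$. Our hypotheses are the following.
\begin{enumerate}
\item[(H0)] There are $\mu,\ell>0$ and an even probability density $\varphi$ in the Schwartz class such that
\[
\sum_je_j(\xi)e_j(\xi')=2\mu R\Big(\frac{\xi-\xi'}\ell\Big),\qquad R(y)=\int e^{i\zeta\cdot y}\varphi(\zeta)\,d\zeta .
\]
\item[(H1)] The number $\gamma:=\gamma_{\alpha+1}$ satisfies $\frac1\alpha<\gamma<1$.
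\end{enumerate}
Hypothesis (H1) says that $\alpha$ lies strictly between the Strauss exponent and the energy-critical exponent. In particular, it holds whenever
\[
1+\frac4d\le\alpha<1+\frac4{(d-2)_+}.
\]

Write $\varphi_a=a^{-d}\varphi(\cdot/a)$. To realize (H0), we take $e_j=g*f_j$, where $(f_j)$ is a real orthonormal basis of $L^2$ and $\hat g$ is a suitable multiple of $\varphi_{1/\ell}^{1/2}$. Then $e_j\in C_b^\infty$ and $\sum_j|\nabla e_j|^2$ is constant. Expanding the square shows that, for every bounded linear map $\Lambda$ from $H^k$ to a Hilbert space,
\begin{equation}\label{cov}
\sum_j|\Lambda(e_jf)|^2=2\mu\int|\Lambda(e^{i\zeta\cdot}f)|^2\varphi_{1/\ell}(\zeta)\,d\zeta .
\end{equation}
In particular $\sum_j|e_jf|_{H^k}^2\le C|f|_{H^k}^2$ for each $k\in\mathbb Z$. The linear equation
\begin{equation}\label{lin}
dX=-i\Delta X\,dt-\mu X\,dt+X\,dW,\qquad X(s)=f,
\end{equation}
is therefore well posed in every $H^k$, with finite moments of all orders \cite{DZ}. We denote its solution by $S(t,s)f$. On $L^2$, the operators $S(t,s)$ are almost surely unitary (Lemma \ref{unit}).

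The main result is the following.

\begin{theorem}\label{main}
Assume (H0) and (H1), and let $V_k=0$ for all $k$. There are constants $\kappa_0,C>0$, $m\ge4$ and $b>1/\alpha$, depending only on $d,\alpha,\varphi$, with the following property. If
\begin{equation}\label{regime}
\mu\ge1,\qquad \mu\ell^2\le\kappa_0,
\end{equation}
then for every $x\in H^1$ equation \eqref{eq} has a unique local strong $H^1$-solution $(X,\tau)$ such that
\begin{equation}\label{prob}
\P(\tau=\infty)\ge1-C\,|x|_{H^1}^m\,\mu^{-2/3}.
\end{equation}
It satisfies $|X(t)|_2=|x|_2$ and
\begin{equation}\label{decay}
\E\int_0^\tau(1+t)^{bm}|X(t)|_{\alpha+1}^m\,dt\le C\,|x|_{H^1}^m\,\mu^{-2/3}.
\end{equation}
Moreover, there is an $L^2$-valued random variable $x_+$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}|X(t)-S(t,0)x_+|_2=0\qquad\text{a.s. on }\{\tau=\infty\}.
\end{equation}
\end{theorem}

\begin{remark}
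By scaling, the theorem is also a statement about one fixed noise with $\mu\ell^2\le\kappa_0$, however weak. The datum $x_L=L^{-2/(\alpha-1)}x(\cdot/L)$ with parameters $(\mu,\ell)$ is equivalent to the datum $x$ with parameters $(\mu L^2,\ell/L)$. Hence the solution issued from $x_L$ is global and scatters with probability $1-O(L^{-4/3})$ as $L\to\infty$. If $\lambda=1$, $\alpha\ge1+4/d$, and $x$ has finite variance and negative energy, then every $x_L$ blows up in the absence of noise. For $\alpha=1+4/d$, all the $x_L$ have the same mass, which may be arbitrarily large.
\end{remark}

Next we restore the controls. As in \cite{BRZ18}, let $\mathcal U_{ad}$ be the set of progressively measurable processes on $[0,T]$ with values in a compact set $U\subset\R^n$.

\begin{theorem}\label{contr}
Assume (H0), (H1) and \eqref{regime}. Let $T<\infty$ and $V_k\in W^{1,\infty}\cap L^{\frac{\alpha+1}{\alpha-1}}$, $0\le k\le n$. For all $x\in H^1$ and $u\in\mathcal U_{ad}$, equation \eqref{eq} has a unique local strong $H^1$-solution $(X^u,\tau^u)$ with $\tau^u\le T$ and
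\[
\P(\tau^u<T)+\E\int_0^{\tau^u}|X^u(t)|^m_{\alpha+1}\,dt\le C_T\,|x|_{H^1}^m\,\mu^{-2/3}.
\]
The constant $C_T$ does not depend on $u,x,\mu,\ell$.
\end{theorem}

The noise in \cite{BRZ16,BRZ18} has finitely many asymptotically flat modes, which (H0) does not allow. On bounded time intervals, blow-up can be prevented within that class too.

\begin{corollary}\label{finite}
Assume (H1), and let $V_k=0$ for all $k$. For all $x\in H^1$, $T<\infty$ and $\varepsilon>0$, there is a noise \eqref{W} with finitely many $e_j\in C_c^\infty(\R^d)$ for which the solution of \eqref{eq} exists in $H^1$ on $[0,T]$ with probability at least $1-\varepsilon$.
\end{corollary}

All three results rest on the following linear estimates.

\begin{theorem}\label{disp}
Assume (H0), and let $2\le r<\infty$ and $1\le m<\infty$. There are $\kappa_0,C>0$, depending only on $d,r,m,\varphi$, such that, if $\mu\ell^2\le\kappa_0$, then for all $t>0$
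\begin{equation}\label{d1}
\big(\E|S(t,0)f|_r^m\big)^{1/m}\le C\,t^{-\gamma_r}|f|_{r'}.
\end{equation}
If in addition $\mu\ge1$, then
\begin{equation}\label{d2}
\big(\E|S(t,0)f|_r^m\big)^{1/m}\le C\,(1+\mu^{2/3}t)^{-\frac32\gamma_r}|f|_{H^{\gamma_r}}.
\end{equation}
\end{theorem}

Estimate \eqref{d1} says that the noise does not spoil the usual dispersion. Estimate \eqref{d2} says that it improves it, even for data with no spatial decay beyond $L^2$.

\begin{remark}
We do not treat the energy-critical power, nor the limit $\mu\to\infty$ with $\ell$ fixed. In view of \cite{dBD05}, the probability in \eqref{prob} should not be expected to equal one in the focusing supercritical case. Note also that Theorem \ref{contr} has a price for the tracking problem of \cite{BRZ18}. As $\mu\to\infty$, the state becomes asymptotically orthogonal in $L^2(0,T;L^2)$ to every fixed deterministic trajectory, whichever admissible control is applied.
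\end{remark}

Section \ref{s3} establishes the renewal inequality, and Section \ref{s4} deduces Theorem \ref{disp} from it. Theorem \ref{main} is proved in Section \ref{s5}, and Theorem \ref{contr} and Corollary \ref{finite} in Section \ref{s6}. The Appendix contains the arguments on $H^1$ regularity and unitarity.

\paragraph{Notations.} We write $|\cdot|_r$ for the norm of $L^r=L^r(\R^d)$, $r'$ for the conjugate exponent, and $\hat f(\zeta)=\int e^{-i\zeta\cdot\xi}f(\xi)\,d\xi$. The letters $c,C$ stand for positive constants whose values may vary. We use the Burkholder inequality in $L^\varrho$ \cite{NVW}: for $1<\varrho,k<\infty$ and progressively measurable $\Phi_j$,
\begin{equation}\label{BDG}
\E\Big|\sum_j\int_0^T\Phi_j\,d\beta_j\Big|_\varrho^k\le C_{\varrho,k}\,\E\Big|\Big(\int_0^T\sum_j|\Phi_j|^2ds\Big)^{1/2}\Big|_\varrho^k .
\end{equation}

\section{A renewal inequality for the linear equation}\label{s3}

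Throughout this section,
\[
2\mu=1,\qquad \nu:=1/\ell\ge1,\qquad r\ge4,\qquad m\ge4,
\]
and $f$ is a Schwartz function. We set
\[
X(t)=S(t,0)f,\qquad A(t)=\big(\E|X(t)|_r^m\big)^{1/m},\qquad p=\frac{2r}{r-2}=\frac d{\gamma_r}\in(2,4].
\]
The process $X$ is continuous in every $H^k$ and has all moments there. Thus $A$ is locally bounded, and the stochastic calculus below is justified.

\begin{proposition}\label{renew}
There are $\eta\in(0,1)$ and $C>0$, depending only on $d,r,m,\varphi$, such that for all $T>0$
\begin{equation}\label{ren}
A(T)^p\le CB(T)+C\nu^{-2d}\int_{\eta\wedge T}^T(1+T-s)^{-3d/2}A(s)^p\,ds,
\end{equation}
where
\[
B(T)=\min\Big\{|e^{-iT\Delta}f|_r^p,\ \ e^{-T}|e^{-iT\Delta}f|_r^p+(1+T)^{-3d/2}|f|_2^p\Big\}.
\]
\end{proposition}

We shall use the Galilean identity
\begin{equation}\label{gal}
e^{-i\sigma\Delta}(e^{i\zeta\cdot}g)(\xi)=e^{i(\zeta\cdot\xi+\sigma|\zeta|^2)}(e^{-i\sigma\Delta}g)(\xi+2\sigma\zeta).
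\end{equation}
Together with \eqref{cov}, it gives, for smooth $g$ and $\sigma>0$,
\begin{equation}\label{sq}
\sum_j|e^{-i\sigma\Delta}(e_jg)|^2=\varphi_{2\nu\sigma}*|e^{-i\sigma\Delta}g|^2 .
\end{equation}

Fix $T>0$ and $\eta\in(0,1)$, and put $\psi_s=\varphi_{2\nu(T-s)}$. For $0\le s\le t\le T$, let $P_{s,t}$ be the probability measure with
\[
\hat P_{s,t}(\zeta)=\exp\Big(-\int_s^t\big(1-R(2\nu(T-s')\zeta)\big)\,ds'\Big).
\]
It is the law of the total displacement of a particle that jumps at rate one during $(s,t)$, a jump at time $s'$ having density $\psi_{s'}$. Conditioning on the time of the last jump, we find
\begin{equation}\label{last}
P_{s,T}=e^{-(T-s)}\delta_0+\int_s^Te^{-(T-t)}\psi_t*P_{s,t}\,dt .
\end{equation}
Define
\[
K_s=\int_s^{T-\eta}e^{-(T-t)}\psi_t*P_{s,t}\,dt\quad\text{for }s<T-\eta,
\]
and $K_s=0$ otherwise. By \eqref{last}, $0\le K_s\le P_{s,T}$.

\begin{lemma}\label{kernel}
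We have $|K_s|_\infty\le|\hat K_s|_1\le C_\eta\,\nu^{-d}(1+T-s)^{-3d/2}$.
\end{lemma}

\noindent{\bf Proof.} Let $\sigma=T-s>\eta$. Then
\[
\hat K_s(\zeta)=\int_\eta^\sigma e^{-a}R(2\nu a\zeta)\exp\Big(-\int_a^\sigma\big(1-R(2\nu a'\zeta)\big)da'\Big)da .
\]
Since $\varphi$ is an even density, $R$ is real, $|R|\le1$, and $1-R(y)\ge c\min(|y|^2,1)$. If $a\le\sigma/2$, we integrate only over $a'\in(\sigma/2,\sigma)$ and see that the last exponential is at most $e^{-c\nu^2\sigma^3|\zeta|^2}+e^{-c\sigma}$. If $a>\sigma/2$, it is at most one. Hence
\[
|\hat K_s(\zeta)|\le e^{-c\nu^2\sigma^3|\zeta|^2}+\int_\eta^\sigma e^{-a}|R(2\nu a\zeta)|\big(e^{-c\sigma}+1_{\{a>\sigma/2\}}\big)\,da .
\]
Integration in $\zeta$ gives $|\hat K_s|_1\le C\nu^{-d}(\sigma^{-3d/2}+\eta^{-d}e^{-c\sigma})$, and the claim follows since $\sigma>\eta$. \hfill$\square$

\medskip
The next lemma bounds the quadratic variation of a smoothed density. Its second inequality contains the gain that makes the argument close.

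\begin{lemma}\label{QV}
Let $K\ge0$ satisfy $\int K\le1$ and $\hat K\in L^1$. Let $\sigma>0$, $g\in\bigcap_kH^k$, $y=e^{-i\sigma\Delta}g$, and
\[
h=\sum_j\big|K*\big(\bar y\,e^{-i\sigma\Delta}(e_jg)\big)\big|^2,\qquad D=K*|y|^2 .
\]
Then
\begin{align}
|h|_{r/4}&\le|D|_{r/2}^2,\label{q1}\\
|h|_{r/4}&\le C\nu^{-d}\,|K|_\infty\,|g|_r^p\,|D|_{r/2}^{2-p/2}.\label{q2}
\end{align}
\end{lemma}

\noindent{\bf Proof.} The Cauchy--Schwarz inequality and \eqref{sq} give $h\le D\,(\varphi_{2\nu\sigma}*D)$, which implies \eqref{q1}.

For \eqref{q2}, set $O_\xi=e^{i\sigma\Delta}\big(K(\xi-\cdot)\,y\big)$. Since the free group is unitary,
\[
K*\big(\bar y\,e^{-i\sigma\Delta}(e_jg)\big)(\xi)=\int e_j\,g\,\overline{O_\xi}\,dz .
\]
By \eqref{cov}, the bound $\varphi_\nu\le C\nu^{-d}$, and Plancherel's theorem,
\begin{equation}\label{h}
h(\xi)\le C\nu^{-d}\int|g(z)|^2|O_\xi(z)|^2\,dz .
\end{equation}
We estimate $O_\xi$ in two ways. First, again by unitarity,
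\begin{equation}\label{O1}
I_0(\xi):=\int|O_\xi(z)|^2dz=(K^2*|y|^2)(\xi)\le|K|_\infty D(\xi).
\end{equation}
Second, Fourier inversion for $K$ and \eqref{gal} give
\[
O_\xi(z)=(2\pi)^{-d}\int\hat K(\zeta)\,e^{i\zeta\cdot\xi}\,e^{-i(\zeta\cdot z+\sigma|\zeta|^2)}\,g(z+2\sigma\zeta)\,d\zeta .
\]
Put $I_1(\xi)=\int|g(z)|^{r-2}|O_\xi(z)|^2dz$. Plancherel's theorem in $\xi$, followed by H\"older's inequality in $z$, yields
\begin{equation}\label{O2}
\begin{aligned}
|I_1|_1&=(2\pi)^{-d}\iint|\hat K(\zeta)|^2|g(z)|^{r-2}|g(z+2\sigma\zeta)|^2\,dz\,d\zeta\\
&\le|K|_2^2\,|g|_r^r\le|K|_\infty|g|_r^r .
\end{aligned}
\end{equation}
Let $\vartheta=2/(r-2)\in(0,1]$. By H\"older's inequality, the integral in \eqref{h} is at most $I_1^\vartheta I_0^{1-\vartheta}$. Since $\frac4r=\vartheta+(1-\vartheta)\frac2r$, we obtain
\[
|h|_{r/4}\le C\nu^{-d}\,|I_1|_1^\vartheta\,|I_0|_{r/2}^{1-\vartheta}.
\]
Now use \eqref{O1}, \eqref{O2}, and the identities $r\vartheta=p$ and $1-\vartheta=2-p/2$. \hfill$\square$

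\medskip
\noindent{\bf Proof of Proposition \ref{renew}.} Let $\|\cdot\|_*$ be the norm of $L^{m/2}(\Omega;L^{r/2})$. For $0\le s\le T$ set
\[
Y_s=e^{-i(T-s)\Delta}X(s),\qquad G_j(s)=e^{-i(T-s)\Delta}(e_jX(s)),\qquad\rho_s=|Y_s|^2 .
\]
Then $Y_T=X(T)$, $\|\rho_T\|_*=A(T)^2$, and
\begin{equation}\label{Y}
dY_s=-\tfrac12Y_s\,ds+i\sum_jG_j\,d\beta_j,\qquad\sum_j|G_j(s)|^2=\psi_s*\rho_s,
\end{equation}
where the last identity is \eqref{sq}.

\smallskip
\emph{Step 1: the equation for the density.} It\^o's formula gives
\[
d\rho_s=(\psi_s*\rho_s-\rho_s)\,ds+\sum_jH_j\,d\beta_j,\qquad H_j=-2\,{\rm Im}(\bar Y_sG_j).
\]
Therefore, for $s\le t\le T$,
\begin{equation}\label{rho}
\rho_t=P_{s,t}*\rho_s+\sum_j\int_s^tP_{s',t}*H_j(s')\,d\beta_j(s').
\end{equation}
In particular $P_{s,T}*\rho_s=\E(\rho_T\mid\F_s)$, so that $\|P_{s,T}*\rho_s\|_*\le A(T)^2$. By \eqref{last} and positivity,
\begin{equation}\label{jensen}
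e^{-(T-s)}\|\rho_s\|_*\le A(T)^2,\qquad\|K_s*\rho_s\|_*\le A(T)^2 .
\end{equation}

\emph{Step 2: the first martingale.} By \eqref{Y},
\[
X(T)=e^{-T/2}Y_0+i\sum_j\int_0^Te^{-(T-t)/2}G_j(t)\,d\beta_j(t).
\]
Hence \eqref{BDG} in $L^r$ gives
\begin{equation}\label{lev1}
A(T)^2\le Ce^{-T}|\rho_0|_{r/2}+C\Big\|\int_0^Te^{-(T-t)}\psi_t*\rho_t\,dt\Big\|_* .
\end{equation}
Put $T'=(T-\eta)_+$. By \eqref{jensen}, the integral over $(T',T)$ has norm at most $\eta A(T)^2$. In the remaining integral we insert \eqref{rho} with $s=0$ and apply the stochastic Fubini theorem:
\begin{equation}\label{split}
\int_0^{T'}e^{-(T-t)}\psi_t*\rho_t\,dt=K_0*\rho_0+M,\qquad M=\sum_j\int_0^{T'}K_s*H_j(s)\,d\beta_j(s).
\end{equation}

\emph{Step 3: the second martingale.} Let $h_s$ be the function $h$ of Lemma \ref{QV} for $K=K_s$, $\sigma=T-s$ and $g=X(s)$. Then $\sum_j|K_s*H_j(s)|^2\le4h_s$. We apply \eqref{BDG} in $L^{r/2}$ and then Minkowski's inequality, which is allowed because $r,m\ge4$:
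\[
\|M\|_*^2\le C\int_0^{T'}\|h_s\|_{L^{m/4}(\Omega;L^{r/4})}\,ds .
\]
For $s\le\eta$, the integrand is at most $A(T)^4$, by \eqref{q1} and \eqref{jensen}. For $s>\eta$, we use \eqref{q2}, H\"older's inequality on $\Omega$, \eqref{jensen} and Lemma \ref{kernel}. They bound the integrand by
\[
C_\eta\,\nu^{-2d}(1+T-s)^{-3d/2}A(s)^pA(T)^{4-p}.
\]
If $J$ denotes the integral in \eqref{ren}, it follows that
\begin{equation}\label{lev2}
\|M\|_*\le C\sqrt\eta\,A(T)^2+C_\eta\,\nu^{-d}J^{1/2}A(T)^{2-p/2}.
\end{equation}

\emph{Step 4: conclusion.} Put $B_0=e^{-T}|\rho_0|_{r/2}+|K_0*\rho_0|_{r/2}$. Combining \eqref{lev1}--\eqref{lev2}, we get
\[
A(T)^2\le C_0B_0+C_0\sqrt\eta\,A(T)^2+C_\eta\,\nu^{-d}J^{1/2}A(T)^{2-p/2},
\]
with $C_0$ independent of $\eta$. Fix $\eta$ so that $C_0\sqrt\eta\le\frac12$. Since $A(T)<\infty$, the middle term can be absorbed. One of the other two terms is then at least $A(T)^2/4$, and so
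\[
A(T)^p\le CB_0^{p/2}+C\nu^{-2d}J .
\]
Finally, $\rho_0=|e^{-iT\Delta}f|^2$ and $\int K_0\le1$, whence
\[
|K_0*\rho_0|_{r/2}\le\min\big\{|e^{-iT\Delta}f|_r^2,\ |K_0|_\infty^{2/p}\,|f|_2^2\big\}.
\]
By Lemma \ref{kernel}, and since $\nu\ge1$ and $p\ge2$, this gives $B_0^{p/2}\le CB(T)$. \hfill$\square$

\section{Proof of Theorem \ref{disp}}\label{s4}

We may assume $m\ge4$ and, by density, that $f$ is a Schwartz function.

Suppose first that $r\ge4$. The change of variables $(t,\xi)\mapsto(2\mu t,\sqrt{2\mu}\,\xi)$ brings us to the setting of Section \ref{s3}, with
\[
\nu=(2\mu\ell^2)^{-1/2},\qquad\tilde f=f\big(\cdot/\sqrt{2\mu}\big).
\]
Let $A$ and $B$ correspond to $\tilde f$. Let $\omega$ be one of the functions $t^{-d}$ or $(1+t/L)^{-3d/2}$, where $L\ge1$. We claim that
\begin{equation}\label{env}
\int_\eta^T(1+T-s)^{-3d/2}\omega(s)\,ds\le C\omega(T),\qquad T\ge\eta,
\end{equation}
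with $C$ independent of $L$. The range $s\ge T/2$ contributes at most $C\omega(T)$, because $3d/2>1$. The range $s\le T/2$ contributes at most $C(1+T)^{-3d/2}\log(2+T)$ for the first function, and at most $C(1+T)^{-3d/2}\min(T,L)$ for the second. Both are bounded by $C\omega(T)$.

Suppose now that $B\le\Theta\omega$ for some constant $\Theta$. For $T\le\eta$, \eqref{ren} gives $A(T)^p\le C\Theta\omega(T)$. For $T_0>\eta$, the finite number $\Sigma=\sup_{[\eta,T_0]}A^p/\omega$ satisfies
\[
\Sigma\le C\Theta+C\nu^{-2d}\Sigma,
\]
by \eqref{ren} and \eqref{env}. If $\kappa_0$ is small enough, the last term can be absorbed. Thus
\begin{equation}\label{transfer}
B\le\Theta\omega\ \text{ on }(0,\infty)\quad\Longrightarrow\quad A^p\le C\Theta\omega\ \text{ on }(0,\infty).
\end{equation}

The free dispersive estimate gives $B(T)\le C\,T^{-d}|\tilde f|_{r'}^p$, since $p\gamma_r=d$. So \eqref{transfer} proves \eqref{d1} in the new variables, and \eqref{d1} is invariant under the scaling.

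For \eqref{d2}, let $L=(2\mu)^{1/3}\ge1$ and $\Theta=\big((2\mu)^{d/(2r)}|f|_{H^{\gamma_r}}\big)^p$. By the embedding $H^{\gamma_r}\subset L^r$ and scaling,
\[
|e^{-iT\Delta}\tilde f|_r^p\le C\Theta,\qquad|\tilde f|_2^p\le L^{3d/2}\Theta .
\]
Using the first entry in the definition of $B$ for $T\le L$, and the second for $T\ge L$, we get $B(T)\le C\Theta(1+T/L)^{-3d/2}$. Apply \eqref{transfer} and return to the original variables. Since $T/L=(2\mu)^{2/3}t$, we obtain \eqref{d2}.

Finally, $|S(t,0)f|_2=|f|_2$ almost surely. Both estimates for $2\le r<4$ follow by complex interpolation, for the linear map $f\mapsto S(t,0)f\in L^m(\Omega;L^r)$, between $r=2$ and $r=4$. \hfill$\square$

\section{Proof of Theorem \ref{main}}\label{s5}

The scheme is the small-data argument of Strauss \cite{Str}, combined with a truncation of the kind used in \cite{dBD99}. The smallness comes from \eqref{d2} rather than from the datum.

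From now on $r=\alpha+1$. By (H1), we can fix $b\in(1/\alpha,\gamma)$ and then $m\ge2\alpha+2$ so large that
\begin{equation}\label{m}
b+\frac2m\le\gamma,\qquad\varrho\gamma<1,\quad\text{where }\varrho=\frac m{m-\alpha}.
\end{equation}
Let $\kappa_0$ be given by Theorem \ref{disp} for these $r$ and $m$, and assume \eqref{regime}. Put
\[
w(t)=(1+t)^b,\qquad\N_t(X)=\Big(\int_0^t\big(w(s)|X(s)|_r\big)^mds\Big)^{1/m}.
\]
Let $\X$ be the Banach space of progressively measurable $L^r$-valued processes with $\|X\|_\X^m:=\E\,\N_\infty(X)^m<\infty$. By \eqref{d2}, and since $w(t)\le(1+\mu^{2/3}t)^b$,
\begin{equation}\label{small}
\|S(\cdot,0)x\|_\X^m\le C|x|_{H^1}^m\int_0^\infty(1+\mu^{2/3}t)^{(b-\frac32\gamma)m}dt\le C|x|_{H^1}^m\,\mu^{-2/3}.
\end{equation}

Let $F$ be progressively measurable and locally square integrable on $\Omega\times\R_+$, with values in $L^{r'}\subset H^{-1}$. Set
\[
\mathcal IF(t)=\int_0^tS(t,s)F(s)\,ds .
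\]
By the stochastic Fubini theorem, $S(\cdot,0)x+\mathcal IF$ is the unique mild solution in $H^{-1}$ of
\begin{equation}\label{inh}
dX=(-i\Delta X-\mu X+F)\,dt+X\,dW,\qquad X(0)=x .
\end{equation}

\begin{lemma}\label{duh}
Suppose that $|F(s)|_{r'}\le w(s)^{-\alpha}g(s)^{\alpha-1}h(s)$, where $g,h\ge0$ are progressively measurable and $\|g\|_{L^m(\R_+)}\le\delta$ almost surely. Then
\[
\|\mathcal IF\|_\X\le C\delta^{\alpha-1}\|h\|_{L^m(\Omega\times\R_+)} .
\]
\end{lemma}

\noindent{\bf Proof.} Write $|S(t,s)F(s)|_r=(t-s)^{-\gamma}|F(s)|_{r'}\,z(t,s)$, with $z=0$ where $F(s)=0$. The operator $S(t,s)$ is independent of $\F_s$ and has the law of $S(t-s,0)$. Hence \eqref{d1} gives $\E(z(t,s)^m\mid\F_s)\le C$. Let
\[
k(t,s)=w(t)\,(t-s)^{-\gamma}\,w(s)^{-\alpha}\,(1+t-s)^{2/m}.
\]
H\"older's inequality in $s$, with exponents $\varrho$, $m/(\alpha-1)$ and $m$, yields
\[
\big(w(t)|\mathcal IF(t)|_r\big)^m\le\|k(t,\cdot)\|_{L^\varrho(0,t)}^m\,\delta^{(\alpha-1)m}\int_0^t\frac{h(s)^mz(t,s)^m}{(1+t-s)^2}\,ds .
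\]
After taking expectations and integrating in $t$, it remains to check that $\|k(t,\cdot)\|_{L^\varrho(0,t)}$ is bounded. For $t\le2$ this follows from $\varrho\gamma<1$. For $t\ge2$, the range $s\le t/2$ contributes at most $Ct^{b+2/m-\gamma}$, because $\alpha b>1$. The range $s\ge t/2$ contributes at most $Ct^{(b+2/m-\gamma)+(1/\varrho-\alpha b)}$. Both exponents are nonpositive by \eqref{m}. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} \emph{Step 1: the truncated equation.} Let $\theta$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be affine in between. For $\delta>0$ and $X\in\X$, put
\[
F_X(t)=-i\lambda\,\theta\big(\N_t(X)/\delta\big)\,|X(t)|^{\alpha-1}X(t),\qquad g_X(t)=w(t)|X(t)|_r\,1_{\{\N_t(X)<2\delta\}} .
\]
Then $\|g_X\|_{L^m(\R_+)}\le2\delta$ and $|F_X|_{r'}\le w^{-\alpha}g_X^\alpha$.

Let $X,X'\in\X$ and $g=g_X+g_{X'}$. At a given time, denote the two cut-offs by $\theta$ and $\theta'$, and suppose for instance that $\theta\le\theta'$. Then $i\lambda(F_X-F_{X'})$ equals
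\[
\theta\,\big(|X|^{\alpha-1}X-|X'|^{\alpha-1}X'\big)+(\theta-\theta')|X'|^{\alpha-1}X' .
\]
It follows that, in either case,
\begin{equation}\label{lip}
|F_X(t)-F_{X'}(t)|_{r'}\le Cw^{-\alpha}g^{\alpha-1}\Big(w|X-X'|_r+\frac g\delta\,\N_t(X-X')\Big).
\end{equation}
The last factor has norm at most $5\|X-X'\|_\X$ in $L^m(\Omega\times\R_+)$. By Lemma \ref{duh},
\[
\|\mathcal IF_X-\mathcal IF_{X'}\|_\X\le C\delta^{\alpha-1}\|X-X'\|_\X .
\]
Fix $\delta=\delta(d,\alpha,\varphi)$ so that $C\delta^{\alpha-1}\le\frac12$. The map $X\mapsto S(\cdot,0)x+\mathcal IF_X$ then has a unique fixed point $X\in\X$. By \eqref{small},
\begin{equation}\label{bound}
\|X\|_\X^m\le2^m\|S(\cdot,0)x\|_\X^m\le C|x|_{H^1}^m\,\mu^{-2/3}.
\end{equation}
By Lemma \ref{reg}, $X$ is continuous in $H^1$. It therefore solves \eqref{inh}, with $F=F_X$, as an It\^o equation in $H^{-1}$. Since ${\rm Re}\langle F_X,X\rangle=0$, It\^o's formula \cite[Theorem 4.2.5]{LR} gives $|X(t)|_2=|x|_2$.

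\smallskip
\emph{Step 2: existence and uniqueness.} Let $\tau=\inf\{t:\N_t(X)\ge\delta\}$. The cut-off equals one up to time $\tau$, so $(X,\tau)$ is a local solution of \eqref{eq}. Estimates \eqref{prob} and \eqref{decay} follow from \eqref{bound} and Markov's inequality.

Let $(X',\tau')$ be another local solution, and put
\[
\sigma=\tau\wedge\tau'\wedge\inf\{t:\N_t(X')\ge\delta\}.
\]
On $[0,\sigma]$ we have $X-X'=\mathcal I\big(1_{[0,\sigma]}(F_X-F_{X'})\big)$, by uniqueness for \eqref{inh}. Now \eqref{lip} and Lemma \ref{duh} give
\[
\|1_{[0,\sigma]}(X-X')\|_\X\le\tfrac12\|1_{[0,\sigma]}(X-X')\|_\X<\infty .
\]
Thus $X=X'$ on $[0,\sigma]$. Then $\N_\sigma(X')=\N_\sigma(X)$, which forces $\sigma=\tau\wedge\tau'$.

\smallskip
\emph{Step 3: scattering.} For $k\in\mathbb N$, let $Z_k=\mathcal I(1_{[k,\infty)}F_X)$. By Lemma \ref{unit}, we may define $x_k=S(k,0)^{-1}X(k)$. For $t\ge k$,
\[
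Z_k(t)=X(t)-S(t,k)X(k)=X(t)-S(t,0)x_k .
\]
In particular $Z_k$ is continuous in $H^1$, and It\^o's formula gives
\[
|Z_k(t)|_2^2=2\,{\rm Re}\int_k^t\langle F_X,Z_k\rangle\,ds .
\]
By H\"older's inequality,
\[
\sup_{t\ge k}|Z_k(t)|_2^2\le2(2\delta)^\alpha\,\N_\infty(Z_k)\,\|w^{-\alpha-1}\|_{L^{m/(m-\alpha-1)}(k,\infty)} .
\]
The last factor tends to zero because $(\alpha+1)b>1$, while $\|Z_k\|_\X\le C\delta^\alpha$ by Lemma \ref{duh}. Hence $\E\sup_{t\ge k}|Z_k(t)|_2^2\to0$.

For $l\ge k$ we have $|x_l-x_k|_2=|Z_k(l)|_2$, so $x_k$ converges in $L^2(\Omega;L^2)$ to some $x_+$. Moreover,
\[
\sup_{t\ge k}|X(t)-S(t,0)x_+|_2\le\sup_{t\ge k}|Z_k(t)|_2+|x_k-x_+|_2\longrightarrow0\quad\text{in }L^2(\Omega).
\]
The left-hand side decreases with $k$, so it also tends to zero almost surely. This proves \eqref{scat}. \hfill$\square$

\section{Proofs of Theorem \ref{contr} and Corollary \ref{finite}}\label{s6}

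\noindent{\bf Proof of Theorem \ref{contr}.} We repeat Steps 1 and 2 of Section \ref{s5} on $[0,T]$, with the additional source
\[
G_X=-i\Big(V_0+\sum_ku_kV_k\Big)X .
\]
By H\"older's inequality, $|G_X|_{r'}\le C|X|_r$, uniformly in $u\in\mathcal U_{ad}$. Conditioning on $\F_s$ and using \eqref{d1}, we get
\[
\|\mathcal IG_X(t)\|_{L^m(\Omega;L^r)}\le C\int_0^t(t-s)^{-\gamma}\|X(s)\|_{L^m(\Omega;L^r)}\,ds .
\]
Equip the restriction of $\X$ to $[0,T]$ with the equivalent norm
\[
\Big(\E\int_0^Te^{-amt}|X(t)|_r^m\,dt\Big)^{1/m},\qquad a>0 .
\]
By Young's inequality, the linear map $X\mapsto\mathcal IG_X$ has norm at most $Ca^{\gamma-1}$. Fix $a$ so that this is at most $\frac14$. Then fix $\delta$, depending on $a$ and $T$, so that $X\mapsto\mathcal IF_X$ has Lipschitz constant at most $\frac14$ in the new norm.

The map $X\mapsto S(\cdot,0)x+\mathcal I(F_X+G_X)$ is a contraction, and its fixed point $X^u$ satisfies \eqref{bound} on $[0,T]$ with a constant $C_T$. Lemma \ref{reg} applies to it. We conclude as in Step 2, with $\tau^u=T\wedge\inf\{t:\N_t(X^u)\ge\delta\}$. \hfill$\square$

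\medskip
\noindent{\bf Proof of Corollary \ref{finite}.} Take $X$, $\tau$ and $\delta$ from Section \ref{s5}. By \eqref{bound}, we can choose $\mu$ and $\ell$ so that $\P(\N_\infty(X)\ge\delta/2)<\varepsilon/2$.

Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$ and $\chi=1$ near the origin. Put $e_j^N=\chi(\cdot/N)e_j$ for $j\le N$, $e_j^N=0$ for $j>N$, and $\mu^N=\frac12\sum_j(e_j^N)^2$. The sums $\sum_j(|e^N_j|^2+|\nabla e_j^N|^2)$ are bounded uniformly in $N$ and $\xi$. Furthermore,
\begin{equation}\label{approx}
|\mu^N-\mu|+\sum_j|e_j^N-e_j|^2\to0\quad\text{boundedly and pointwise.}
\end{equation}

By \cite{BRZ16}, equation \eqref{eq} with the coefficients $e_j^N$ has a unique maximal $H^1$-solution $X^N$. It belongs locally to the Strichartz spaces of $W^{1,r}$-valued functions, and its $H^1$ norm is unbounded near the maximal time $\tau_N^*$ if this time is finite. Let
\[
\sigma_N=T\wedge\tau_N^*\wedge\inf\{t<\tau_N^*:\N_t(X^N)\ge\delta\}.
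\]
We apply \eqref{stri} and \eqref{nl} of the Appendix, with $k=1$, to $X^N$ stopped before $\sigma_N$, on consecutive intervals of a small length independent of $N$. An additional stopping time makes all norms finite, and is then removed by monotone convergence. This gives
\begin{equation}\label{unif}
\sup_N\E\sup_{t<\sigma_N}|X^N(t)|_{H^1}^m<\infty .
\end{equation}
In particular $\sigma_N<\tau_N^*$ almost surely.

On $[0,\sigma_N\wedge\tau]$, the difference $D^N=X^N-X$ satisfies
\begin{align*}
dD^N={}&\big[-i\Delta D^N-\mu^ND^N-(\mu^N-\mu)X\big]\,dt\\
&-i\lambda\big(|X^N|^{\alpha-1}X^N-|X|^{\alpha-1}X\big)\,dt+i\sum_j\big[e_j^ND^N+(e_j^N-e_j)X\big]\,d\beta_j .
\end{align*}
We apply \eqref{stri} with $k=0$ in the same way, now together with \eqref{nl0}. The two terms that do not vanish with $D^N$ tend to zero, by \eqref{approx} and dominated convergence. Hence $\sup_{t\le\sigma_N\wedge\tau}|D^N(t)|_2\to0$ in probability. By \eqref{unif} and the inequality $|D|_r\le C|D|_2^{1-\gamma}|D|_{H^1}^\gamma$, also $\N_{\sigma_N\wedge\tau}(D^N)\to0$ in probability.

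On the event $\{\N_\infty(X)<\delta/2,\ \sigma_N<T\}$ we have $\tau=\infty$ and $\N_{\sigma_N}(D^N)\ge\delta/2$. Its probability therefore tends to zero. Thus $\P(\tau_N^*>T)\ge1-\varepsilon$ for large $N$. \hfill$\square$

\section{Appendix}

Let $q=2/\gamma>2$, so that $(q,r)$ is an admissible pair. For $k\in\{0,1\}$ and $I=[t_0,t_0+h]$ with $h\le1$, put
\[
\St^k(I)=C(I;H^k)\cap L^q(I;W^{k,r}).
\]
The mild solution of $dX=(-i\Delta X+F+G)\,dt+\sum_j\Phi_j\,d\beta_j$ satisfies
\begin{equation}\label{stri}
\begin{aligned}
\E\|X\|_{\St^k(I)}^m\le C\,\E\Big[&|X(t_0)|_{H^k}^m+\|F\|_{L^{q'}(I;W^{k,r'})}^m+\|G\|^m_{L^1(I;H^k)}\\
&+\Big(\int_I\sum_j|\Phi_j|_{H^k}^2\,ds\Big)^{m/2}\Big].
\end{aligned}
\end{equation}
For the first three terms, this is the usual Strichartz estimate \cite{Caz}. For the last, it is the stochastic Strichartz estimate \cite{BM,Ho}. The latter follows from the homogeneous estimate and the Burkholder inequalities in $H^k$ and in the $2$-smooth space $L^q(I;W^{k,r})$.

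By \eqref{m}, $\epsilon:=1-\gamma-\frac{\alpha-1}m$ is positive. On every subinterval of $I$, H\"older's inequality gives
\begin{align}
\big\||X|^{\alpha-1}X\big\|_{L^{q'}W^{1,r'}}&\le Ch^\epsilon\,\|X\|_{L^mL^r}^{\alpha-1}\|X\|_{L^qW^{1,r}},\label{nl}\\
\big\||X|^{\alpha-1}X-|X'|^{\alpha-1}X'\big\|_{L^{q'}L^{r'}}&\le Ch^\epsilon\big(\|X\|_{L^mL^r}+\|X'\|_{L^mL^r}\big)^{\alpha-1}\|X-X'\|_{L^qL^r}.\label{nl0}
\end{align}

\begin{lemma}\label{reg}
The fixed points constructed in Sections \ref{s5} and \ref{s6} belong to $L^m(\Omega;\St^1([0,T]))$ for every finite $T$ in their interval of definition.
\end{lemma}

\noindent{\bf Proof.} Constants may here depend on $\mu$ and $\ell$. Let $\|\cdot\|_I$ be the norm of $L^m(\Omega;\St^1(I))$. For $G=-\mu X$ and $\Phi_j=ie_jX$, the last two terms of \eqref{stri} are at most $(Ch^{1/2}\|X\|_I)^m$. By contraction on short intervals, the linear equation \eqref{inh} therefore has a solution in $L^m(\Omega;\St^1)$ whenever its source lies in $L^m(\Omega;L^{q'}W^{1,r'}+L^1H^1)$. By uniqueness in $H^{-1}$, this solution is $S(\cdot,0)x+\mathcal IF$.

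Consider the Picard iterates
\[
X^{(0)}=0,\qquad X^{(l+1)}=S(\cdot,0)x+\mathcal I\big(F_{X^{(l)}}+G_{X^{(l)}}\big),
\]
where $G_X=0$ in the setting of Section \ref{s5}. The cut-off and \eqref{nl} give
\[
\|F_X\|_{L^{q'}(I;W^{1,r'})}\le Ch^\epsilon(2\delta)^{\alpha-1}\|X\|_{L^q(I;W^{1,r})}.
\]
Also $\|G_X\|_{L^1(I;H^1)}\le Ch\|X\|_{L^\infty(I;H^1)}$, since $V_k\in W^{1,\infty}$. By induction, all the iterates lie in $L^m(\Omega;\St^1([0,T]))$. For $h$ small and independent of $l$,
\[
\|X^{(l+1)}\|_I\le C\|X^{(l+1)}(t_0)\|_{L^m(\Omega;H^1)}+\tfrac12\|X^{(l)}\|_I .
\]
Induction over the consecutive intervals of length $h$ gives $\sup_l\|X^{(l)}\|_{[0,T]}<\infty$.

Since $X^{(l)}\to X$ in $\X$, weak compactness shows that $X$ belongs to $L^m(\Omega;L^q(0,T;W^{1,r}\cap H^1))$. Hence the source $F_X+G_X$ has the regularity required in the first paragraph, and the lemma follows. \hfill$\square$

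\begin{lemma}\label{unit}
For each $s\ge0$, the operators $S(t,s)$, $t\ge s$, have a version that is almost surely a strongly continuous family of isometries of $L^2$. For each fixed $t$, $S(t,s)$ is almost surely unitary.
\end{lemma}

\noindent{\bf Proof.} We may take $s=0$. It\^o's formula gives $|S(t,0)f|_2=|f|_2$ for all $t$, almost surely. Apply this to a countable dense $\mathbb Q[i]$-subspace of $H^1$ and extend by continuity. This proves the first claim.

Iterating the mild equation expresses $S(t,0)f$ as an orthogonal series of multiple It\^o integrals. The integrands of order $l$ are
\[
i^le^{-\mu t}\,e^{-i(t-s_l)\Delta}e_{j_l}\cdots e^{-i(s_2-s_1)\Delta}e_{j_1}e^{-is_1\Delta}f,\qquad0<s_1<\dots<s_l<t .
\]
Pair the series with $g\in L^2$, apply It\^o's isometry, and sum over $f$ in an orthonormal basis. Since $\sum_je_j^2=2\mu$, we obtain
\[
\E|S(t,0)^*g|_2^2=e^{-2\mu t}\sum_{l\ge0}\frac{(2\mu t)^l}{l!}\,|g|_2^2=|g|_2^2 .
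\]
As $|S(t,0)^*g|_2\le|g|_2$ almost surely, equality holds almost surely. Letting $g$ run through a countable dense set, we see that $S(t,0)^*$ is also an isometry. \hfill$\square$

\begin{thebibliography}{99}\small

\bibitem{BN} G. Bal, A. Nair, Complex Gaussianity of long-distance random wave processes, preprint, 2024.

\bibitem{Bang} O. Bang, P. L. Christiansen, F. If, K. \O. Rasmussen, Y. B. Gaididei, Temperature effects in a nonlinear model of monolayer Scheibe aggregates, \emph{Phys. Rev. E} 49 (1994).

\bibitem{BRZ16} V. Barbu, M. R\"ockner, D. Zhang, Stochastic nonlinear Schr\"odinger equations, \emph{Nonlinear Anal.} 136 (2016).

\bibitem{BRZ17} V. Barbu, M. R\"ockner, D. Zhang, Stochastic nonlinear Schr\"odinger equations: no blow-up in the non-conservative case, \emph{J. Differential Equations} 263 (2017).

\bibitem{BRZ18} V. Barbu, M. R\"ockner, D. Zhang, Optimal bilinear control of nonlinear stochastic Schr\"odinger equations driven by linear multiplicative noise, \emph{Ann. Probab.} 46 (2018); arXiv:1607.06652.

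\bibitem{BDD} M. Barton-Smith, A. Debussche, L. Di Menza, Numerical study of two-dimensional stochastic NLS equations, \emph{Numer. Methods Partial Differential Equations} 21 (2005).

\bibitem{BM} Z. Brze\'zniak, A. Millet, On the stochastic Strichartz estimates and the stochastic nonlinear Schr\"odinger equation on a compact Riemannian manifold, \emph{Potential Anal.} 41 (2014).

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{DZ} G. Da Prato, J. Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, 2nd ed., Cambridge University Press, 2014.

\bibitem{DP} D. A. Dawson, G. C. Papanicolaou, A random wave process, \emph{Appl. Math. Optim.} 12 (1984).

\bibitem{dBD99} A. de Bouard, A. Debussche, A stochastic nonlinear Schr\"odinger equation with multiplicative noise, \emph{Comm. Math. Phys.} 205 (1999).

\bibitem{dBD05} A. de Bouard, A. Debussche, Blow-up for the stochastic nonlinear Schr\"odinger equation with multiplicative noise, \emph{Ann. Probab.} 33 (2005).

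\bibitem{DDM} A. Debussche, L. Di Menza, Numerical simulation of focusing stochastic nonlinear Schr\"odinger equations, \emph{Physica D} 162 (2002).

\bibitem{DT} A. Debussche, Y. Tsutsumi, 1D quintic nonlinear Schr\"odinger equation with white noise dispersion, \emph{J. Math. Pures Appl.} 96 (2011).

\bibitem{FX} C. Fan, W. Xu, Decay of the stochastic linear Schr\"odinger equation in $d\ge3$ with small multiplicative noise, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 9 (2021).

\bibitem{FXZ} C. Fan, W. Xu, Z. Zhao, Long time behavior of stochastic NLS with a small multiplicative noise, \emph{Comm. Math. Phys.} 404 (2023).

\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Delayed blow-up by transport noise, \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem{FL} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations, \emph{Probab. Theory Related Fields} 180 (2021).

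\bibitem{GS} J. Garnier, K. S\o lna, Fourth-moment analysis for wave propagation in the white-noise paraxial regime, \emph{Arch. Ration. Mech. Anal.} 220 (2016).

\bibitem{Gl} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, \emph{J. Math. Phys.} 18 (1977).

\bibitem{HRZ} S. Herr, M. R\"ockner, D. Zhang, Scattering for stochastic nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 368 (2019).

\bibitem{Ho} F. Hornung, The nonlinear stochastic Schr\"odinger equation via stochastic Strichartz estimates, \emph{J. Evol. Equ.} 18 (2018).

\bibitem{JK} A. M. Jayannavar, N. Kumar, Nondiffusive quantum transport in a dynamically disordered medium, \emph{Phys. Rev. Lett.} 48 (1982).

\bibitem{LR} W. Liu, M. R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.

\bibitem{NVW} J. van Neerven, M. Veraar, L. Weis, Stochastic integration in UMD Banach spaces, \emph{Ann. Probab.} 35 (2007).

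\bibitem{OT} M. Ohta, G. Todorova, Remarks on global existence and blowup for damped nonlinear Schr\"odinger equations, \emph{Discrete Contin. Dyn. Syst.} 23 (2009).

\bibitem{RGBC} K. \O. Rasmussen, Y. B. Gaididei, O. Bang, P. L. Christiansen, The influence of noise on critical collapse in the nonlinear Schr\"odinger equation, \emph{Phys. Lett. A} 204 (1995).

\bibitem{SZZ} M. Spitz, D. Zhang, Z. Zhao, Regularization by noise for the energy- and mass-critical nonlinear Schr\"odinger equations, preprint, 2025.

\bibitem{Str} W. A. Strauss, Nonlinear scattering theory at low energy, \emph{J. Funct. Anal.} 41 (1981).

\bibitem{Z20} D. Zhang, Optimal bilinear control of stochastic nonlinear Schr\"odinger equations: mass-(sub)critical case, \emph{Probab. Theory Related Fields} 178 (2020); arXiv:1902.03559.

\end{thebibliography}

\end{document}
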